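\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\im}{\mathrm i}
\newcommand{\E}{\mathcal E}\newcommand{\I}{\mathcal I}\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathsf N}\newcommand{\n}{\mathsf n}\newcommand{\z}{\mathbf z}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}
\title{On weak interaction between ground states and a potential with arbitrary spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a moving ground state of the NLS in $\R^3$ which interacts weakly with a decaying potential $V$ is asymptotically stable, with no hypothesis on the spectrum of $-\Delta+V$. The result holds for any number of ground states, with internal modes, and for perturbations in $H^1$. If $-\Delta+V$ is regular at $0$ and has at most one eigenvalue, we obtain the full asymptotics in $H^1$ with no lower bound on the speeds. The main new estimate says that waves emitted near the potential vary slowly in angle, so that only a small part of them reaches a ground state.
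\end{abstract}

\section{Introduction}

This paper concerns the solutions of
\begin{equation}\label{NLS}
\im u_t=Hu+\beta(|u|^2)u,\qquad H=-\Delta+V(x),\qquad u(0)=u_0\in H^1(\R^3),
\end{equation}
which start near a sum of moving ground states of the equation with $V=0$. Fix $M_0>1$. We begin with three hypotheses.
\begin{itemize}
\item[(H1)] $V\in C^1(\R^3,\R)$ and $|V|+|\nabla V|\le\gamma\la x\ra^{-4}$, with $0\le\gamma\le M_0$.
\item[(H2)] $\beta\in C^\infty(\R,\R)$, $\beta(0)=0$, and for some $p<5$ we have $|\frac{d^k}{ds^k}\beta(s^2)|\le C_k|s|^{p-k-1}$ for $|s|\ge1$ and $k\ge0$.
\item[(H3)] For $\omega$ in an open interval $\mathcal O\subset(0,\infty)$ the equation $-\Delta\phi+\omega\phi+\beta(\phi^2)\phi=0$ has a positive radial solution $\phi_\omega$, smooth in $\omega$ with values in the Schwartz class, and $\frac d{d\omega}\|\phi_\omega\|_2^2>0$. The operator $-\Delta+\omega+\beta(\phi_\omega^2)+2\beta'(\phi_\omega^2)\phi_\omega^2$ has exactly one negative eigenvalue, and the $\partial_{x_a}\phi_\omega$ span its kernel.
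\end{itemize}
Problem \eqref{NLS} is locally well posed in $H^1$, its solutions lie in $L^2_{\rm loc}W^{1,6}$, and charge and energy are conserved \cite{Caz}. For $g=(\vartheta,y,v)\in\R\times\R^3\times\R^3$ put
\[T_gf(x)=e^{\im\vartheta+\frac\im2v\cdot(x-y)}f(x-y).\]

\subsection{Statement of the main results}

Fix $K\ge1$ and $\omega_1^0,\dots,\omega_K^0\in\mathcal O$. For each $\omega_*\in\{\omega^0_j\}$ we assume the following about the linearization $\mathcal L$ at $\phi_{\omega_*}$, defined in Sect.~\ref{sec:lin}.
\begin{itemize}
\item[(H4)] $\mathcal L$ has no eigenvalues in its essential spectrum, and the thresholds $\pm\im\omega_*$ are not resonances.
\item[(H5)] The Fermi golden rule \eqref{FGR} holds for some refined profile.
\end{itemize}
The hypotheses of Cuccagna and Maeda \cite{CM1} imply (H4) and (H5), see Lemma \ref{lem:CM}. Without internal modes (H5) is automatic.

Let $g_j^0=(\vartheta_j^0,y_j^0,v_j^0)$, $M=1+\max_j|v_j^0|$ and $0<\delta\le1$. Call a Lipschitz path $y_j$ \emph{admissible} if $y_j(0)=y_j^0$ and $|\dot y_j-v_j^0|\le\delta$. The perturbation and the interaction are measured by
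\begin{align*}
\epsilon&=\Big\|e^{-\frac\im2v_1^0\cdot x}\Big(u_0-\sum_jT_{g_j^0}\phi_{\omega_j^0}\Big)\Big\|_{H^1},\\
\I&=\sup_{\text{admissible }y_1,\dots,y_K}\int_0^\infty\Big(\gamma\sum_j\la y_j\ra^{-2}+\sum_{j\ne l}\la y_j-y_l\ra^{-2}\Big)dt .
\end{align*}

\begin{theorem}\label{thm1}
Assume {\rm(H1)--(H5)}. There are $\epsilon_0,C>0$, depending only on $\beta$, $M_0$ and the ground states, with the following property. Let $|v_j^0|\ge\max\{M/M_0,2\delta\}$ for all $j$, and let
\[\E_0:=\epsilon+\I^{1/2}\le\epsilon_0\delta .\]
Then $u$ exists for all $t\ge0$. There are $\omega_j^+\in\mathcal O$, $v_j^+\in\R^3$, $h_+\in H^1$, and $C^1$ functions $\vartheta_j,y_j$ with $y_j(t)/t\to v_j^+$, such that
\begin{gather}
u(t)=\sum_jT_{(\vartheta_j(t),y_j(t),v_j^+)}\phi_{\omega_j^+}+e^{\im t\Delta}h_++u_{\rm tr}(t),\label{dec}\\
\sum_j\big(|\omega_j^+-\omega_j^0|+|v_j^+-v_j^0|\big)+\|h_+\|_2+\sup_t\|u_{\rm tr}(t)\|_2\le C\E_0.\label{size}
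\end{gather}
Moreover $\|h_+\|_{H^1}+\sup_t\|u_{\rm tr}(t)\|_{H^1}\le CM\E_0$, and
\begin{equation}\label{trapped}
\lim_{t\to\infty}\|u_{\rm tr}(t)\|_{L^2(|x|\ge t^{9/10})}=0 .
\end{equation}
\end{theorem}

Here $H$ may have any number of eigenvalues, and an eigenvalue or a resonance at $0$. The term $u_{\rm tr}$ is what the potential retains. It can be identified in two cases. Suppose that $0$ is neither an eigenvalue nor a resonance of $H$, and that
\begin{itemize}
\item[(a)] $H$ has no eigenvalue, or
\item[(b)] $H$ has exactly one eigenvalue and $V$ is a Schwartz function.
\end{itemize}
In case (b) let $\psi_0$ be the normalized positive eigenfunction. There is a family of small bound states $\Psi_\zeta=\zeta\psi_0+O(|\zeta|^3)$, smooth in $\zeta\in\C$ near $0$ with values in every weighted Sobolev space, with
\[H\Psi_\zeta+\beta(|\Psi_\zeta|^2)\Psi_\zeta=E_\zeta\Psi_\zeta,\qquad E_\zeta\in\R,\qquad \Psi_{e^{\im\theta}\zeta}=e^{\im\theta}\Psi_\zeta ,\]
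see \cite{GNT} and \cite[Proposition 1.1]{CM2}. In case (a) set $\zeta=0$ and $\Psi_\zeta=0$. Put $M_1=1+\max_j|v_j^0-v_1^0|$ in case (a), and $M_1=M$ in case (b).

\begin{theorem}\label{thm2}
Assume {\rm(H1)--(H5)} and {\rm(a)} or {\rm(b)}. There are $\epsilon_0,C>0$, which now depend also on $V$ but are uniform for small $\gamma$, with the following property. For arbitrary velocities, if
\[\E_0:=\epsilon+\I\le\epsilon_0\delta,\]
then $u$ exists for all $t\ge0$, \eqref{dec} and \eqref{size} hold with $y_j(t)/t\to v_j^+$, and
\[\lim_{t\to\infty}\|u_{\rm tr}(t)-\Psi_{\zeta(t)}\|_{H^1}=0 .\]
In case {\rm(b)}, $|\zeta|\le C\E_0$ and $\zeta(t)\exp(\im\int_0^tE_{\zeta(s)}ds)$ converges. Furthermore
\[u=\sum_jT_{(\vartheta_j,y_j,v_j)}(\phi_{\omega_j}+A_j)+\Psi_\zeta+\rho,\]
where $(\omega_j(t),v_j(t))\to(\omega_j^+,v_j^+)$, $A_j(t)\to0$ in the weighted space $\Sigma_{10}$, and
\begin{equation}\label{W1}
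\|e^{-\frac\im2v_1^0\cdot x}h_+\|_{H^1}+\|e^{-\frac\im2v_1^0\cdot x}\rho\|_{L^a_tW^{1,b}_x}\le CM_1\E_0
\end{equation}
whenever $2/a+3/b=3/2$ and $2\le b\le6$.
\end{theorem}

\begin{remark}
Theorem 1.1 of \cite{CM1} treats $K=1$, case (a), Schwartz $u_0$ and $V$, and $|v^0|>M_0^{-1}$. It measures the interaction by $\gamma\sup_{\hat e}\int_0^\infty\la y^0+t|v^0|\hat e\ra^{-2}dt$, over the unit vectors within a small angle $\delta_0$ of $v^0$. Let $d$ be the distance from $0$ to the cone swept by these rays. That quantity is then $\gtrsim\gamma/(|v^0|\la d\ra)$. For $\delta=\delta_0/(4M_0)$, admissible paths stay in the cone and advance along its axis at speed at least $|v^0|/2$, so $\I\lesssim\gamma/(|v^0|\la d\ra)$. Hence Theorem \ref{thm2} recovers the result of \cite{CM1}. Theorem \ref{thm1} removes its spectral hypothesis on $H$ for distant, small and rapidly crossed potentials alike.
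\end{remark}

\begin{remark}
Let $K=1$, $0<|v^0|\le1$ and $\delta=|v^0|/2$. Then $\I\lesssim\gamma/|v^0|$, so Theorem \ref{thm2} applies at any initial position if $\epsilon\ll|v^0|$ and $\gamma\ll|v^0|^2$. The last condition is optimal up to a constant. Take $V=-\gamma\la x\ra^{-4}/5$, $y^0=0$ and $\epsilon=0$. If $|v^0|^2\le c\gamma$, the energy of $u_0$ is below the free energy $\mathbf E_0(\phi_{\omega^0})$. An escaping ground state plus a free wave has energy at least $\mathbf E_0(\phi_{\omega^+})$. Conservation of charge gives $\omega^+\le\omega^0$, and $\mathbf E_0(\phi_\omega)$ decreases with $\omega$. So such asymptotics are impossible.
\end{remark}

\begin{remark}
Let $V=0$, let the velocities be distinct, and let $\delta\le\frac18\min_{j\ne l}|v_j^0-v_l^0|$. A pair contributes $O(|v_j^0-v_l^0|^{-1})$ to $\I$. It contributes $O(d^{-1}|v_j^0-v_l^0|^{-1})$ if it starts at distance $d$ and is moving apart. So Theorem \ref{thm2} gives asymptotic stability in $H^1$ of separated multisolitons, and of multisolitons with fast collisions.
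\end{remark}

For $K=1$ and $V=0$, asymptotic stability with internal modes is due to Cuccagna \cite{Cu3} and Bambusi \cite{B}; a shorter proof is in \cite{CM3}. The closest work after \cite{CM1} is \cite{CM2}. It treats case (b) for $K=1$, speeds bounded below and $H^1$ data, and in that setting it has \eqref{W1} without the factor $M_1$. Deng, Soffer and Yao \cite{DSY} treat a narrow soliton without internal modes deflected by a positive potential. Asymptotic stability of multisolitons was proved by Perelman \cite{P} and by Rodnianski, Schlag and Soffer \cite{RSS2}, for localized perturbations and without internal modes; see \cite{ChM} for dimension one. Martel, Merle and Tsai \cite{MMT} proved orbital stability in $H^1$ for large relative speeds. We know of no earlier result without spectral hypotheses on $H$, nor of one on asymptotic stability of multisolitons of \eqref{NLS} in the energy space.

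We do not determine $u_{\rm tr}$ for general $V$. This would include the description of all small solutions of \eqref{NLS}, which to our knowledge is open. The exponent $9/10$ is not claimed to be optimal, and \eqref{trapped} is proved in $L^2$, not in $H^1$. The Fermi golden rule remains a hypothesis. Weakly localized remainders like $u_{\rm tr}$ also appear in \cite{T,LS}.

The proofs in \cite{CM1,CM2} rest on dispersion for charge transfer models \cite{RSS1}, and so on the spectrum of $H$. In Theorem \ref{thm1} we regard $Vu$ instead as a localized source which need not decay in time. The dispersive estimate bounds its effect at distance $d$ by $d^{-1/2}$, and this just fails to be square integrable along a trajectory. We gain a power by comparing the emitted wave with its rotations (Lemma \ref{lem:rot}). That angular regularity yields decay at infinity is a classical idea. We also borrow refined profiles from \cite{CM3}, the treatment of modulation terms from Beceanu \cite{Be}, the decomposition near $\Psi_\zeta$ from \cite{GNT}, and the double Duhamel argument from Tao \cite{T}.

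\section{Set up}

Increasing $p$, we assume $3\le p<5$ and put $q=p+1$. Let
\[\N(u)=\beta(|u|^2)u,\quad U(t)=e^{\im t\Delta},\quad\la f,g\ra=\mathrm{Re}\int f\bar g,\quad\Omega(f,g)=\la\im f,g\ra .\]
The space $\Sigma_n$ has norm $\|f\|_{H^n}+\|\la x\ra^nf\|_2$, and $O_\Sigma(c)$ denotes a function of norm $\lesssim c$ in $\Sigma_{10}$. Let $Y=L^q+L^\infty$ and $Y'=L^{q'}\cap L^1$. Let $X_\pm$ have the norms
\[\|f\|_-=\|\la x\ra^{-2}f\|_q,\qquad\|f\|_+=\|\la x\ra^2f\|_{q'},\]
and let $X_\pm(y)$ be the same spaces with the weight centered at $y$. Then $X_+\subset Y'\subset L^{6/5}$ and $L^6\subset Y\subset X_-$. With $\nu=3/2-3/q<1$,
\begin{equation}\label{disp}
\|U(t)\|_{Y'\to Y}\le k(t):=C\min\{t^{-\nu},t^{-3/2}\},\qquad k\in L^1(0,\infty).
\end{equation}
Put $\mathbf S=L^\infty_tL^2\cap L^2_tL^6$ and $\mathbf S'=L^1_tL^2+L^2_tL^{6/5}$. If $f_t=\im\Delta f+F$, then \cite{KT}
\begin{equation}\label{str}
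\|f\|_{\mathbf S}\lesssim\|f(0)\|_2+\|F\|_{\mathbf S'},
\end{equation}
and $U(-t)f(t)$ converges in $L^2$ when $F\in\mathbf S'(0,\infty)$. In cases (a) and (b), the continuous part of $e^{-\im tH}$ satisfies the $L^1\to L^\infty$ estimate \cite{GS}, uniformly for small $\gamma$ \cite{RS}. So it satisfies \eqref{str} too.

With $W(r)=|r|^2+|r|^{p-1}$ we have $|\N(r)-\N(r')|\lesssim(W(r)+W(r'))|r-r'|$. If $\|r\|_{L^2\cap L^q}\le\mu\le1$, then $W(r)$ has norm $\lesssim\mu^2$ in $L^1\cap L^{q/(q-2)}$. Hence
\begin{equation}\label{W}
\|W(r)f\|_{Y'}\lesssim\mu^2\|f\|_Y,\qquad\|W(r)f\|_{6/5}\lesssim\mu^2\|f\|_6 .
\end{equation}

\subsection{The linearization}\label{sec:lin}

Let $Q(u)=\frac12\|u\|_2^2$ and $P(u)=\frac12\mathrm{Im}\int\bar u\nabla u$. Let $\mathbf E_0$ be the free energy, so that $\nabla\mathbf E_0(u)=-\Delta u+\N(u)$, and let $\mathbf E=\mathbf E_0+\frac12\la Vu,u\ra$. For $\phi_*=\phi_{\omega_*}$ define
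\[S=\mathbf E_0+\omega_*Q,\qquad\mathcal B=\nabla^2S(\phi_*),\qquad\mathcal V=-\im\N'(\phi_*),\qquad\mathcal L=-\im\mathcal B=\im(\Delta-\omega_*)+\mathcal V.\]
These operators are real linear, and spectral notions refer to their complexifications. We use the following known consequences of (H3) and (H4).
\begin{itemize}
\item The generalized kernel of $\mathcal L$ is spanned by $\im\phi_*$, $\partial_\omega\phi_\omega|_{\omega_*}$, $\partial_{x_a}\phi_*$ and $\im x_a\phi_*$. On its $\Omega$-orthogonal complement $\mathcal B$ is positive definite \cite{W}.
\item The other eigenvalues are $\pm\im\lambda_1,\dots,\pm\im\lambda_{\mathbf n}$, with $0<\lambda_k<\omega_*$ and $\mathbf n\ge0$. Their eigenfunctions, the internal modes, are Schwartz functions. Let $P_d$ be the projection on the whole discrete spectrum and $P_c=1-P_d$. Then $\Omega$ is nondegenerate on $\mathrm{Ran}\,P_d$, whose $\Omega$-orthogonal complement is $\mathrm{Ran}\,P_c$ \cite{CPV}.
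\item $e^{t\mathcal L}P_c$ is uniformly bounded on $L^2$ and has norm $\lesssim|t|^{-3/2}$ from $L^1$ to $L^\infty$ \cite{Cu1,CPV,S}. So it satisfies \eqref{disp}.
\end{itemize}

\subsection{Refined profiles}

Let $\mathbf R$ be the set of minimal elements of $\{\alpha\in\mathbb N_0^{\mathbf n}:\lambda\cdot\alpha>\omega_*\}$. They have $|\alpha|\ge2$. For $z\in\C^{\mathbf n}$ put
\[\z=(z^\alpha)_{\alpha\in\mathbf R},\qquad Z=|\z|,\qquad\Lambda=\mathrm{diag}(\lambda\cdot\alpha)_{\alpha\in\mathbf R}.\]
Given a family $\phi=\phi[\omega,z]$, define for $\mathsf e=(a,b,c,d,e)\in\R\times\R^3\times\R^3\times\R\times\C^{\mathbf n}$
\[\T\mathsf e=\im a\phi-b\cdot\nabla\phi+\tfrac\im2c\cdot x\,\phi+d\,\partial_\omega\phi+D_z\phi\,e .\]

\begin{definition}\label{def}
A \emph{refined profile} is a pair of $C^3$ maps $\phi[\omega,z]\in\Sigma_{30}$ and $\widetilde\Xi[\omega,z]\in\R^8\times\C^{\mathbf n}$, defined near $(\omega_*,0)$, with the following properties. Here $\kappa=|z|+|\omega-\omega_*|$.
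\begin{itemize}
\item[(i)] $\phi[\omega,0]=\phi_\omega$ and $\widetilde\Xi[\omega,0]=(\omega,0,0,0,0)$. The map $\xi=D_z\phi[\omega_*,0]$ is a real linear bijection onto the space of internal modes.
\item[(ii)] The last component $\tilde z$ of $\widetilde\Xi$ satisfies $|(D_z\z)\tilde z+\im\Lambda\z|\lesssim\kappa Z$.
\item[(iii)] $\mathcal R:=-\im\nabla\mathbf E_0(\phi)-\T\widetilde\Xi$ satisfies $\|\mathcal R-G\z\|_{\Sigma_{20}}\lesssim\kappa Z$, for a fixed real linear map $G:\C^{\mathbf R}\to P_c\Sigma_{20}$.
\end{itemize}
\end{definition}

In particular $\mathrm{Ran}\,\T[\omega_*,0]=\mathrm{Ran}\,P_d$. A recursive construction of refined profiles is given in \cite[Sect.~2]{CM3}. Define quadratic forms on $\C^{\mathbf R}$ by
\begin{equation}\label{Gamma}
\mathcal Q(\mathbf w)=\int_0^\infty\la\mathcal BG\mathbf w,e^{\tau\mathcal L}Ge^{\im\Lambda\tau}\mathbf w\ra d\tau,\qquad
\Gamma(\mathbf w)=\lim_{L\to\infty}\frac1L\int_0^L\mathcal Q(e^{-\im\Lambda s}\mathbf w)ds .
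\end{equation}
Thus $\Gamma(\z)$ is the mean power radiated by the source $Ge^{-\im\Lambda t}\z$. The Fermi golden rule asks that, for some $c>0$,
\begin{equation}\label{FGR}
\Gamma(\z)\ge cZ^2\qquad\text{for all }z\in\C^{\mathbf n}.
\end{equation}

\begin{lemma}\label{lem:CM}
Hypotheses {\rm(H7)--(H11)} of \cite{CM1}, at $\omega_*$, imply {\rm(H4)} and {\rm(H5)}.
\end{lemma}

\begin{proof}
(H4) is part of (H7) and (H10) there. We use the normal form of \cite{Cu0} and \cite[Lemmas 5.4 and 5.7]{CM1}. Consider the functions near $\phi_\omega$ with the same charge and momentum as $\phi_\omega$. The normal form gives coordinates $(\tau,z,f)$ on this set, of any prescribed regularity also in $\omega$. Here $\tau\in\R^4$ is phase and translation, and $(z,f)$ agrees to first order with the splitting into internal and continuous modes. At $f=0$ the free equation reads
\begin{align*}
\dot z_k&=-\im\lambda_k(\omega)z_k+\sum c_{k\alpha\alpha'}(\omega)z^\alpha\bar z^{\alpha'}+O(|z|^{2N+1}),\\
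\dot f&=-\im\sum z^\alpha\bar z^{\alpha'}G_{\alpha\alpha'}(\omega)+O(|z|^{2N+1}),
\end{align*}
where $N\ge1$ and $(N+1)\min\lambda_k>\omega_*$. In the first sum $\lambda\cdot(\alpha-\alpha')=\lambda_k$, and $\alpha'\ne0$ by their (H9). In the second sum $|\lambda\cdot(\alpha-\alpha')|>\omega_*$.

Let $\phi[\omega,z]$ be the point $(0,z,0)$, and read $\widetilde\Xi$ off $(\dot\tau,\dot z)$. Then (i) holds. A monomial $z^\alpha\bar z^{\alpha'}$ with $\lambda\cdot\alpha>\omega_*$ is $O(|z|Z)$ unless $\alpha\in\mathbf R$ and $\alpha'=0$. The same is true with $\alpha,\alpha'$ exchanged, and $|z|^{2N+1}\lesssim|z|Z$. This gives (ii) and (iii), with $G\z$ the part of $\dot f$ at $\omega_*$ which contains the $z^\alpha$, $\alpha\in\mathbf R$, and their conjugates.

In the notation of \cite[Sect.~8.3]{CM1}, $\im\mathcal L$ is the matrix operator $\mathcal K$, and the terms of $G\z$ of frequency $s>0$ give the source $\mathbf G(s,z)$. The form $\la\mathcal B\cdot,\cdot\ra$ is a positive multiple of the Hermitian form $(\sigma_3\mathcal K\cdot,\cdot)$. The integral in \eqref{Gamma} produces $-R^+_{\mathcal K}(s)\mathbf G(s,z)$, and the average removes products of different frequencies. So $\Gamma(\z)$ is a fixed positive multiple of $\sum_ss\,\mathrm{Im}(\sigma_3R^+_{\mathcal K}(s)\mathbf G(s,z),\mathbf G(s,z))$. Their (H11) is \eqref{FGR} for this sum.
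\end{proof}

\section{Formulation of the system}

An index $j$ refers to the objects attached to $\omega_*=\omega_j^0$. With $T_j=T_{g_j(t)}$ and $\phi_j=\phi_j[\omega_j(t),z_j(t)]$ we write
\begin{equation}\label{ansatz}
u=\sum_j\Phi_j+r,\quad\Phi_j=T_j\phi_j,\quad\eta_j=T_j^{-1}r,\quad\Omega(\eta_j,\T_j\mathsf e)=0\ \text{ for all }\mathsf e .
\end{equation}
For $j\ne l$ and $\psi,\psi'$ bounded in $\Sigma_{10}$, decay and integration by parts give
\begin{equation}\label{cross}
|\la T_j\psi,T_l\psi'\ra|\lesssim\kappa_{jl}:=(1+|y_j-y_l|+|v_j-v_l|)^{-2}.
\end{equation}
Integrating $\la y_j-y_l\ra^{-2}$ along straight paths for a unit of time shows that $\kappa_{jl}\lesssim\I$ at $g_j=g_j^0$. So the matrix of $\Omega$ on the sum of the tangent spaces is close to an invertible block diagonal matrix. The implicit function theorem, applied to $h_j$ in $T_j=T_{g_j^0}T_{h_j}$, gives \eqref{ansatz} at $t=0$, with
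\[r(0)=u_0-\sum_jT_{g_j^0}\phi_{\omega_j^0}+\sum_jT_jO_\Sigma(\epsilon).\]
In particular $\|\nabla r(0)\|_2\lesssim M\epsilon$ and, at $t=0$,
\begin{equation}\label{init}
|z_j|+|\omega_j-\omega_j^0|+|v_j-v_j^0|+|y_j-y_j^0|+\|r\|_2+\sup_s\|U(s)r\|_q\lesssim\epsilon .
\end{equation}
The decomposition continues, with $C^1$ parameters, as long as $\|r\|_2$, $z_j$, $\omega_j-\omega_j^0$ and $\kappa_{jl}$ stay small.

For a $C^1$ path $g(t)$ put $a=\dot\vartheta-\frac12v\cdot\dot y+\frac14|v|^2$ and $b=\dot y-v$. Then
\begin{equation}\label{gal}
(\partial_t-\im\Delta)T_g\psi=T_g\big(\partial_t-\im\Delta+\im a-b\cdot\nabla+\tfrac\im2\dot v\cdot x\big)\psi .
\end{equation}
Hence, with $\mathcal X=-\im\nabla\mathbf E_0$ and $\Xi_j'=(a_j,b_j,\dot v_j,\dot\omega_j,\dot z_j)-\widetilde\Xi_j$,
\begin{equation}\label{Phi}
\partial_t\Phi_j=\mathcal X(\Phi_j)+T_j(\T_j\Xi_j'-\mathcal R_j).
\end{equation}
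Put $\n_j=\|\eta_j\|_-+Z_j$ and $\mu=\epsilon_0^{(1-\nu)/2}$. We may assume $\E_0>0$.

\begin{proposition}\label{prop}
In the setting of either theorem there is $C_0$ such that the following holds for small $\epsilon_0$. Suppose that, on $[0,t_*]$,
\begin{gather}
\sum_j\big(\|\n_j\|_{L^2_t}+\|(z_j,\omega_j-\omega_j^0,v_j-v_j^0)\|_{L^\infty_t}\big)\le\E:=C_0\E_0,\label{B1}\\
\|r\|_{L^\infty_t(L^2\cap L^q)}\le\mu,\label{B2}\\
|y_j(0)-y_j^0|+\int_0^{t_*}(|\dot y_j-v_j^0|-\delta)_+dt\le1\quad\text{for all }j.\label{B3}
\end{gather}
Then these inequalities hold with their right sides halved.
\end{proposition}

\section{Linear dispersion}

In this section $\varpi$ denotes bounded increasing functions with $\varpi(0+)=0$. They do not depend on the time interval or on the velocities.

\begin{lemma}\label{lem:one}
Let $g(t)$ be a $C^1$ path with $\int_J(|a-\omega_*|+|b|+|\dot v|)\le\kappa$ whenever $|J|\le1$. Put $\mathcal U(t,s)=T_{g(t)}^{-1}U(t-s)T_{g(s)}$. Let $\eta,I\in L^2X_-$ and $F\in L^2X_+$ satisfy $\eta(t)=I(t)+\int_0^t\mathcal U(t,s)(\mathcal V\eta+F)ds$. Then
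\begin{multline*}
\Big\|\eta-\int_0^te^{(t-s)\mathcal L}P_cF\,ds\Big\|_{L^2X_-}\\
\lesssim\|I\|_{L^2X_-}+\|P_d\eta\|_{L^2X_-}+\varpi(\kappa)\big(\|\eta\|_{L^2X_-}+\|F\|_{L^2X_+}\big).
\end{multline*}
\end{lemma}

\begin{proof}
By \eqref{gal}, $\mathcal U(t,s)=T_hU(t-s)$, where $h=(\vartheta',y',v')$ vanishes at $t=s$ and
\[\dot v'=-\dot v,\qquad\dot y'=v'-b,\qquad\dot\vartheta'=-a+\tfrac14|v'|^2-\tfrac12\dot v\cdot y'.\]
Let $U_*(t)=e^{-\im\omega_*t}U(t)$ and $\kappa\le1$. If $1/L\le t-s\le L$, the explicit kernels of $\mathcal U(t,s)$ and $U_*(t-s)$ differ by at most $C_L\kappa\la x\ra\la x'\ra$. Since $q>3$, their difference has norm $\lesssim C_L\kappa$ from $X_+$ to $X_-$. For all $t>s$ both have norm $\lesssim k(t-s)$. By Young's inequality,
\[\tilde I=I+\int_0^t(\mathcal U(t,s)-U_*(t-s))(\mathcal V\eta+F)ds\]
is bounded in $L^2X_-$ by the right side of the claim.

Now $f=\eta-\tilde I$ solves $f_t=\mathcal Lf+\mathcal V\tilde I+F$ with $f(0)=0$. Therefore
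\[\eta=\tilde I-P_d\tilde I+P_d\eta+\int_0^te^{(t-s)\mathcal L}P_c(\mathcal V\tilde I+F)ds .\]
We conclude by \eqref{disp} for $e^{t\mathcal L}P_c$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $y_1,y_2$ be Lipschitz paths with $|\dot y_i-v_i|\le1$ for constant vectors $v_i$. If $\int_0^\infty\la y_1-y_2\ra^{-2}dt\le\kappa$, then
\[\Big\|\int_0^tU(t-s)f(s)ds\Big\|_{L^2_tX_-(y_1(t))}\le\varpi(\kappa)\|f\|_{L^2_tX_+(y_2(t))}.\]
\end{lemma}

\begin{proof}
The operator is bounded by \eqref{disp}. By Galilean invariance let $v_2=0$. Insert a smooth cutoff $\psi(t-s)$, equal to $1$ on $[1/L,L]$ and supported in $[1/(2L),2L]$. The error is small for large $L$, because $k\in L^1$. The kernel is now bounded by $C_L$. So restricting the source to $|x'-y_2(s)|\le R$ and the output to $|x-y_1(t)|\le R$ costs $C_L/R$.

The remaining operator is bounded from $L^2_tL^1_x$ to $L^2_tL^\infty_x$. By interpolation it suffices to show that its norm on $L^2_{t,x}$ tends to $0$ with $\kappa$, for fixed $L$ and $R$. Constants below depend on $L$ and $R$. By finite overlap we may assume that $f$ is supported in $n\le s\le n+1$ and that $\|f\|_{L^2_{t,x}}=1$. Then $f$ is supported in a fixed ball around $x_0=y_2(n)$, and the output is bounded and supported in $n\le t\le n+2L+1$.

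Let $d$ be large. The times with $|y_1-y_2|\le d$ have measure at most $\la d\ra^2\kappa$, so they contribute $O(d\sqrt\kappa)$. At the other times the output is supported in a set $\mathbf T\subset\{|x-x_0|\ge d/2\}$ which lies within bounded distance of a straight line. By van der Corput's lemma, the Fourier transform in $\tau$ of $\psi(\tau)\tau^{-3/2}e^{\im|x-x'|^2/4\tau}$ is $O(|x-x'|^{-1})$. By Plancherel's theorem in $t$, the squared norm of this part is $\lesssim\int_{\mathbf T}|x-x_0|^{-2}dx\lesssim1/d$. Choose $d$ large and then $\kappa$ small.
\end{proof}

\section{Proof of Proposition \ref{prop}}

Time norms are over $[0,t_*]$. Implicit constants do not depend on $C_0$, $t_*$, $\delta$, the positions or the velocities. We write $o(1)$ for quantities which tend to $0$ uniformly as $\epsilon_0\to0$ with $C_0$ fixed. In particular $\E^2\le\E_0$, $\I\le\E_0$ and $\n_j\lesssim\mu=o(1)$.

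Project $\dot y_j$ on the ball of radius $\delta$ around $v_j^0$, and continue by a straight line after $t_*$. By \eqref{B3} this gives an admissible path within distance $1$ of $y_j$ on $[0,t_*]$. Put
\[\iota(t)=\gamma\sum_j\la y_j\ra^{-2}+\sum_{j\ne l}\la y_j-y_l\ra^{-2}.\]
Integrating along the admissible paths over $[0,\infty)$, $[t,t+1/M]$ and $[t,t+1]$, we get
\begin{equation}\label{iota}
\|\iota\|_{L^1}\lesssim\I,\qquad\iota\lesssim\min\{1,M\I\},\qquad\kappa_{jl}\lesssim\min\{\iota,\I\}.
\end{equation}
Since $\gamma\varpi(\I/\gamma)=o(1)$, Lemma \ref{lem:two} gives, for $l\ne j$,
\begin{equation}\label{off}
\Big\|T_j^{-1}\int_0^tU(t-s)T_lF\,ds\Big\|_{L^2X_-}+\gamma\Big\|T_j^{-1}\int_0^tU(t-s)F\,ds\Big\|_{L^2X_-}\le o(1)\|F\|_{L^2X_+}.
\end{equation}
Note also that $\|Vf\|_+\lesssim\gamma\min\{\|f\|_2,\|f\|_6\}$.

\subsection{The modulation equations}

\begin{lemma}\label{lem:mod}
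We have $|\Xi_j'|\lesssim\E\n_j+\n_j^2+\iota$, and
\begin{equation}\label{r}
r_t=\im\Delta r-\im Vr-\im\N(r)+\sum_jT_jF_j+\mathcal J,\qquad F_j=\mathcal V_j\eta_j+G_j\z_j+F_j',
\end{equation}
with $\|F_j'\|_+\le o(1)\n_j$ and $\|\mathcal J\|_{L^1\cap L^2}\lesssim\iota$.
\end{lemma}

\begin{proof}
By \eqref{Phi}, the first equation in \eqref{r} holds with $F_j,\mathcal J$ replaced by
\begin{align*}
F_j^\circ&=-\im[\N(\phi_j+\eta_j)-\N(\phi_j)-\N(\eta_j)]+\mathcal R_j-\T_j\Xi_j',\\
\mathcal J^\circ&=-\im V\sum_j\Phi_j-\im\Big[\N(u)-\N(r)-\sum_j(\N(\Phi_j+r)-\N(r))\Big].
\end{align*}
By Taylor's formula the first bracket is $\N'(\phi_j)\eta_j+O(|\phi_j|W(\eta_j))$. The last term has norm $\lesssim\mu\|\eta_j\|_-$ in $X_+$. The second bracket is $O(\sum_{j\ne l}|\Phi_j\Phi_l|(1+|r|^{p-2}))$. As $2\le2(p-2)\le q$, we get $\|\mathcal J^\circ\|_{L^1\cap L^2}\lesssim\iota$.

Fix $j$ and drop it from the notation. Then
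\begin{gather}
\partial_t(\Phi+r)=\mathcal X(\Phi)+D\mathcal X(\Phi)r+\mathcal N,\label{calN}\\
\mathcal N=-\im[\N(\Phi+r)-\N(\Phi)-\N'(\Phi)r]-\im Vr+\mathcal J^\circ+\sum_{l\ne j}T_lF_l^\circ .\nonumber
\end{gather}
The bracket is $O(|r|^2+|r|^p)$. Using \eqref{cross},
\begin{equation}\label{Nest}
|\la\mathcal N,T\psi\ra|\lesssim\Big(\n^2+\iota+\sum_{l\ne j}\kappa_{jl}|\Xi_l'|\Big)\|\psi\|_{\Sigma_{10}} .
\end{equation}
By \eqref{gal},
\[\eta_t=\mathcal L\eta+\mathcal D\eta+\mathcal R-\T\Xi'+T^{-1}\mathcal N,\]
where $\mathcal D=-\im(a-\omega_*)+b\cdot\nabla-\frac\im2\dot v\cdot x-\im(\N'(\phi)-\N'(\phi_*))$ has coefficients $O(\E+|\Xi'|)$.

Differentiate $\Omega(\eta,\T\mathsf e)=0$ for $|\mathsf e|=1$. We have $\partial_t\T\mathsf e=O_\Sigma(\E+|\Xi'|)$. Since $\mathcal L$ preserves $\mathrm{Ran}\,P_d$, we have $\Omega(\mathcal L\eta,\T\mathsf e)=-\Omega(\eta,\mathcal L\T\mathsf e)=O(\E\n)$. Since $G=P_cG$, we have $\Omega(\mathcal R,\T\mathsf e)=O(\E Z)$. Nondegeneracy of $\Omega$ now gives
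\[|\Xi'|\lesssim\E\n+\n^2+\iota+\sum_{l\ne j}\kappa_{jl}|\Xi_l'|.\]
By \eqref{iota} all $\Xi_l'$ are bounded, and then the last sum is $O(\iota)$, here and in \eqref{Nest}. Finally split $\Xi'$ into parts of sizes $o(1)\n$ and $O(\iota)$, and move the contribution of the second part into $\mathcal J$.
\end{proof}

\subsection{Bounds on the continuous mode}

Pair \eqref{r} with $r$. Since $\|F_j\|_+\lesssim\n_j$, we get $|\frac d{dt}\|r\|_2^2|\lesssim\sum_j\n_j^2+\iota\|r\|_2$. Hence
\begin{equation}\label{mass}
\|r\|_{L^\infty L^2}\lesssim\E .
\end{equation}
It follows that $Vr$, $\N(r)$ and the $T_jF_j$ have norm $\lesssim\E+o(1)\mu$ in $Y'$. Also $k*\iota\lesssim\I^{1-\nu}\le\mu^2$, by \eqref{iota}. So Duhamel's formula, \eqref{disp} and \eqref{init} give $\|r(t)\|_Y\le o(1)\mu$. Since $Y\cap L^2\subset L^q$, this improves \eqref{B2}.

Split $r=r_{\rm s}+w$, where
\begin{equation}\label{w}
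w(t)=-\im\int_0^tU(t-s)(Vr+\N(r))ds .
\end{equation}
By \eqref{str} and \eqref{r}, $\|r_{\rm s}\|_{\mathbf S}\lesssim\E$.

\subsection{Almost conserved quantities}

Fix $j$ and drop it. Let $\mathcal C(u)$ be $Q$, $S$ or a component of $P$, evaluated at $e^{-\frac\im2v^0\cdot x}u$. Put
\[\widehat{\mathcal C}=\mathcal C(\Phi)+\la\nabla\mathcal C(\Phi),r\ra .\]
We have $\la\nabla\mathcal C,\mathcal X\ra=0$ identically. This identity, its derivative in the direction $r$, \eqref{Phi} and \eqref{calN} give
\begin{equation}\label{Chat}
\frac d{dt}\widehat{\mathcal C}=\la\nabla\mathcal C(\Phi),\mathcal N\ra+\la\nabla^2\mathcal C(\Phi)T(\T\Xi'-\mathcal R),r\ra=O(\n^2+\iota).
\end{equation}
So $\widehat{\mathcal C}$ has total variation $\lesssim\E^2+\I$.

For $Q$ and $P$ we have $\widehat{\mathcal C}=\mathcal C(\Phi)$, by \eqref{ansatz}. The internal modes are $\Omega$-orthogonal to $\im\phi_*$ and $\nabla\phi_*$. Therefore
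\[\widehat Q=Q(\phi_\omega)+O(\E^2),\qquad\widehat P=\tfrac12(v-v^0)\widehat Q+O(\E^2).\]
By (H3) and \eqref{init},
\begin{equation}\label{par}
|\omega-\omega^0|+|v-v^0|\lesssim\epsilon+\I+\E^2\lesssim\E_0 .
\end{equation}
Moreover $|\dot y-v^0|\le C\E+C(\n^2+\iota)$, and $C\E\le CC_0\epsilon_0\delta\le\delta$. This improves \eqref{B3}.

For $S$ we have $T^{-1}\nabla\mathcal C(\Phi)=O_\Sigma(\E)$, and $-\im T^{-1}\nabla\mathcal C(\Phi)$ lies in $\mathrm{Ran}\,\T+\mathcal R$. Using \eqref{mass}, \eqref{par} and $\nabla S(\phi_*)=0$, we obtain
\begin{equation}\label{Shat}
\begin{gathered}
\frac d{dt}\widehat S=-\la\mathcal BG\z,\eta\ra+o(1)\n^2+O(\E\iota),\\
\widehat S=S(\phi_*)+\tfrac12\la\mathcal B\xi z,\xi z\ra+O(\E\E_0).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:grad}
In the setting of Theorem \ref{thm1}, $\|r\|_{L^\infty H^1}\lesssim M\E$.
\end{lemma}

\begin{proof}
$\mathbf E_0$ is a linear combination of the functionals $\mathcal C$, with coefficients $O(M^2)$. So $\widehat{\mathbf E}_j=\mathbf E_0(\Phi_j)+\la\nabla\mathbf E_0(\Phi_j),r\ra$ varies by $O(M^2(\E^2+\I))$. By Taylor's formula, \eqref{cross} and \eqref{iota},
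\[\mathbf E(u)=\sum_j\widehat{\mathbf E}_j+\tfrac12\|\nabla r\|_2^2+O\big(M^2\I+\|r\|_2^2+\|r\|_q^q\big).\]
Here $\|r\|_q^q\lesssim\mu^{q-2}\|r\|_{H^1}^2$ and $\I\le\E^2$. Conservation of $\mathbf E$, \eqref{mass} and $\|\nabla r(0)\|_2\lesssim M\epsilon$ give the claim.
\end{proof}

\subsection{Waves emitted near the potential}

\begin{lemma}\label{lem:rot}
In the setting of Theorem \ref{thm1} there is $m(t)\ge0$ with $\|m\|_{L^2}\le o(1)\E$ and $\|w(t)\|_Y\lesssim\E+m(t)$, such that the following holds. For each $\ell$ larger than a fixed constant there is $n_\ell(t)\ge0$ with
\[\sup_{|y|\ge M\ell}\|w(t)\|_{L^q(B(y,1))}\lesssim m(t)+n_\ell(t),\qquad\int_Jn_\ell^2\,dt\lesssim\ell^{-1/7}\E^2\]
for every interval $J\subset[0,t_*]$ with $|J|\le\ell$.
\end{lemma}

\begin{proof}
Let $O$ be a rotation by an angle at most $\theta$, and let $\varphi(t)=\|w(t)\circ O-w(t)\|_Y$. Rotations commute with $U$ and $\N$. By (H1) and Lemma \ref{lem:grad},
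\[\|(Vr)\circ O-Vr\|_{Y'}\lesssim\theta\,\big\||x|\nabla(Vr)\big\|_{Y'}\lesssim\theta M\E .\]
By \eqref{W}, $\|\N(r)\circ O-\N(r)\|_{Y'}\lesssim\mu^2(\varphi+\|r_{\rm s}\|_6)$. So \eqref{w} gives
\[\varphi\le C\theta M\E+C\mu^2k*(\varphi+\|r_{\rm s}\|_6).\]
Since $C\mu^2\|k\|_{L^1}\le\frac12$, iteration yields
\begin{equation}\label{ang}
\varphi(t)\lesssim\theta M\E+m(t),\qquad m:=\sum_{n\ge1}(C\mu^2k\,*)^n\|r_{\rm s}\|_6 .
\end{equation}
The function $m$ does not depend on $O$, and $\|m\|_{L^2}\lesssim\mu^2\E$. The same iteration without the rotation gives $\|w\|_Y\lesssim\E+m$.

Next let $\chi$ be a cutoff at scale $M\ell$, equal to $0$ for $|x|\le M\ell/4$ and to $1$ for $|x|\ge M\ell/2$. By Lemma \ref{lem:grad},
\[\|[\Delta,\chi]r\|_2+\|\chi Vr\|_2\lesssim\E/\ell .\]
Apply \eqref{str} on $J$ to the equation for $\chi r$ which follows from \eqref{r}, and absorb $\chi\N(r)$ by \eqref{W}. Since $|J|\le\ell$, we get $\|\chi r\|_{L^2(J,L^6)}\lesssim\E$. As $w=r-r_{\rm s}$,
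\begin{equation}\label{far}
\|w\|_{L^2(J,L^6(|x|\ge M\ell/2))}\lesssim\E .
\end{equation}

Let $|y|\ge M\ell$. Rotate $B(y,1)$ about an axis orthogonal to $y$ by the angles $4i/|y|$, for integers $0\le i\le\ell^{3/7}$. The images are disjoint and lie in $|x|\ge M\ell/2$. On one of them the $L^6$ norm of $w(t)$ is at most $\ell^{-1/14}\|w(t)\|_{L^6(|x|\ge M\ell/2)}$. Compare this ball with $B(y,1)$ by \eqref{ang}, where $\theta M\le4\ell^{-4/7}$. This gives the first claim, with
\[n_\ell(t)=\ell^{-1/14}\|w(t)\|_{L^6(|x|\ge M\ell/2)}+\ell^{-4/7}\E .\]
The second claim follows from \eqref{far}.
\end{proof}

\begin{lemma}\label{lem:inc}
In the setting of either theorem, $\|T_j^{-1}w\|_{L^2X_-}\lesssim\E_0+o(1)\E$.
\end{lemma}

\begin{proof}[Proof in the setting of Theorem \ref{thm1}]
An admissible path advances in the direction $v_j^0$ at speed at least $|v_j^0|/2\gtrsim M$. So for $\ell\ge1$ the times with $|y_j|\le8M\ell$ lie in an interval of length $\lesssim\ell$.

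Suppose $4M\ell\le|y_j(t)|<8M\ell$. The region $|x|\le2M\ell$ contributes to $\|T_j^{-1}w\|_-$ at most $C(M\ell)^{3/q-2}\|w\|_Y$. Cover its complement by unit balls and use Lemma \ref{lem:rot}. We get
\[\|T_j^{-1}w\|_-\lesssim m+n_\ell+\ell^{-5/4}\E .\]
Square, integrate, and sum over $\ell=L,2L,4L,\dots$ for a large $L$. The times with $|y_j|\ge4ML$ contribute $\lesssim(L^{-1/14}+o(1))\E$.

The other times lie in an interval $J_0$ of length $\lesssim L$. We have $\|\N(r)\|_{Y'}\lesssim\mu^2(\E+m+\|r_{\rm s}\|_6)$, so the term $\N(r)$ in \eqref{w} contributes $\lesssim\mu^2L^{1/2}\E$ on $J_0$. Next, $\|Vr\|_+\lesssim\gamma\E$ at all times. The part of this source with $s<\inf J_0-L^2$ contributes $\lesssim L^{-1/2}\E$, by \eqref{disp}. The rest, up to $\sup J_0$, has norm $\lesssim\gamma L\E$ in $L^2X_+$ and contributes $o(1)L\E$, by \eqref{off}. Since $L$ is arbitrary, the total is $o(1)\E$.
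\end{proof}

\begin{proof}[Proof in the setting of Theorem \ref{thm2}]
In case (a) let $\rho=r$ and $\zeta'=0$. In case (b) the implicit function theorem gives $r=\Psi_\zeta+\rho$ with $\Omega(\rho,D_\zeta\Psi\,e)=0$ for all $e\in\C$. Here $|\zeta|\lesssim\|r\|_2$, and we put $\zeta'=\dot\zeta+\im E_\zeta\zeta$. In both cases
\begin{equation}\label{rho}
\rho_t=-\im H\rho-\im(\N(r)-\N(\Psi))-D_\zeta\Psi\,\zeta'+\sum_jT_jF_j+\mathcal J .
\end{equation}

In case (b), Hardy's inequality shows that $\gamma\ge1/4$, so $\la y_j\ra^{-2}\lesssim\iota$. Differentiate the orthogonality conditions. The terms linear in $\rho$ cancel, apart from those containing $\zeta'$, by the $\zeta$-derivative of $-\im\nabla\mathbf E(\Psi_\zeta)=D_\zeta\Psi(-\im E_\zeta\zeta)$. Hence
\begin{equation}\label{zeta}
|\zeta'|\lesssim\|\rho\|_-^2+\iota\lesssim\mu\|\rho\|_6+\iota .
\end{equation}
The same conditions bound the component of $\rho$ along $\psi_0$ by $o(1)\min\{\|\rho\|_2,\|\rho\|_6\}$. So in both cases \eqref{W} and the Strichartz estimates for $H$ give
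\begin{equation}\label{rhoS}
\|\rho\|_{\mathbf S}\lesssim\E .
\end{equation}
The equation of $\Psi_\zeta$ turns \eqref{w} into
\[w=\Psi_{\zeta(t)}-U(t)\Psi_{\zeta(0)}-\int_0^tU(t-s)\big[\im V\rho+\im(\N(r)-\N(\Psi))+D_\zeta\Psi\,\zeta'\big]ds .\]
In $L^2_tX_-(y_j)$ the first term is $\lesssim\E\|\iota\|_{L^2}=o(1)\E$ and the second is $\lesssim\epsilon$. The term with $V\rho$ is $o(1)\E$, by \eqref{off} and \eqref{rhoS}. The last two are $\lesssim\I+o(1)\E$, by \eqref{str}, \eqref{W} and \eqref{zeta}.
\end{proof}

\subsection{The discrete modes and the Fermi golden rule}

Duhamel's formula for \eqref{r} puts $\eta_j$ in the form of Lemma \ref{lem:one}, with $F=G_j\z_j$ and
\[I=T_j^{-1}\Big(U(t)r(0)+w+\int_0^tU(t-s)\Big[\mathcal J+T_jF_j'+\sum_{l\ne j}T_lF_l\Big]ds\Big).\]
By Lemma \ref{lem:mod}, the constant $\kappa$ of Lemma \ref{lem:one} is $o(1)$. By \eqref{str}, \eqref{off} and Lemma \ref{lem:inc}, $\|I\|_{L^2X_-}\lesssim\E_0+o(1)\E$. By \eqref{ansatz}, $\|P_d\eta_j\|_-\lesssim\E\n_j$. Dropping $j$, we conclude that
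\begin{equation}\label{eta}
\Big\|\eta-\int_0^te^{(t-s)\mathcal L}G\z(s)\,ds\Big\|_{L^2X_-}\lesssim\E_0+o(1)\E .
\end{equation}

Fix $t_1\le t_*$. Let $\mathbf w=\z$ on $[0,t_1]$ and $\mathbf w=0$ elsewhere. By Definition \ref{def}(ii), Lemma \ref{lem:mod} and $|\alpha|\ge2$,
\[|\dot\z+\im\Lambda\z|\lesssim\E(\n+\iota).\]
The two jumps of $\mathbf w$ are $O(\E^2)$. Hence, uniformly for $|s|\le L$,
\begin{equation}\label{inv}
\|\mathbf w(\cdot+s)-e^{-\im\Lambda s}\mathbf w\|_{L^2(\R)}\le C_Lo(1)\E .
\end{equation}
By \eqref{eta},
\[\int_0^{t_1}\la\mathcal BG\z,\eta\ra dt=\int_\R\int_0^\infty\la\mathcal BG\mathbf w(t),e^{\tau\mathcal L}G\mathbf w(t-\tau)\ra\,d\tau\,dt+O(\E\E_0)+o(1)\E^2 .\]
The range $\tau\ge L$ contributes $O(L^{-1/2}\E^2)$, and for $\tau\le L$ we use \eqref{inv}. So the double integral is $\int\mathcal Q(\mathbf w(t))dt+o(1)\E^2$. By translation invariance and \eqref{inv}, this equals $\int\mathcal Q(e^{-\im\Lambda s}\mathbf w(t))dt+C_Lo(1)\E^2$ for $0\le s\le L$. Average in $s$. Since $L$ is arbitrary, the double integral is $\int_0^{t_1}\Gamma(\z)dt+o(1)\E^2$.

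Now integrate \eqref{Shat}. By \eqref{FGR}, \eqref{init} and the positivity of $\mathcal B$ on the internal modes,
\[|z(t_1)|^2+\int_0^{t_1}Z^2dt\lesssim\E\E_0+o(1)\E^2 .\]
By \eqref{eta}, $\|\eta\|_{L^2X_-}\lesssim\|Z\|_{L^2}+\E_0+o(1)\E$. Together with \eqref{par}, this bounds the left side of \eqref{B1} by $C(\sqrt{C_0}+o(1)C_0)\E_0$. That is at most $\E/2$ if we choose $C_0$ large and then $\epsilon_0$ small. Proposition \ref{prop} is proved.\qed

\section{End of the proof of Theorems \ref{thm1} and \ref{thm2}}

By \eqref{init} and continuity, \eqref{B1}--\eqref{B3} hold as long as $u$ exists. Then $u$ is bounded in $L^2\cap L^q$, hence in $H^1$ by conservation of energy. So $u$ is global, and all the estimates above hold on $[0,\infty)$.

The set $\mathbf R$ contains a pure power of each component of $z_j$. Since $Z_j\in L^2$ and $\dot z_j$ is bounded, $z_j\to0$. By \eqref{Chat}, $\widehat Q$ and $\widehat P$ converge. So $\omega_j\to\omega_j^+$ and $v_j\to v_j^+$. Also $|\dot y_j-v_j|\lesssim|z_j|+\n_j+\iota$, so $y_j(t)/t\to v_j^+$. The difference between $\Phi_j$ and the $j$-th term of \eqref{dec} is $O(\E)$ in $L^2$ and $O(M\E)$ in $H^1$, and it tends to $0$ in $H^1$. It remains to describe $r$.

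\subsection{General potentials}

\begin{lemma}\label{lem:dd}
Let $f(s)$ be bounded in $Y'$ and supported in $|x|\le\frac12s^{9/10}$. Suppose that $r_2(t)=\int_0^tU(t-s)f(s)ds$ is bounded in $L^2$. Then $U(-t)r_2(t)$ has a weak limit $h$, and $\|r_2(t)-U(t)h\|_{L^2(|x|\ge t^{9/10})}\to0$.
\end{lemma}

\begin{proof}
For $\psi\in L^1\cap L^2$ we have $|\la U(-s)f(s),\psi\ra|\lesssim s^{-3/2}$, so the weak limit exists. Put $e(t)=r_2(t)-U(t)h$. Then $e(t)=-\int_t^\infty U(t-s')f(s')ds'$ weakly. Let $\chi_t=1-\varphi(t^{-9/10}x)$, where $\varphi\in C_c^\infty(B(0,1))$, $0\le\varphi\le1$, and $\varphi=1$ on $|x|\le1/2$.

Let $K_t$ be the kernel of $U(t)$. For $s<t<s'$, completing the square shows that $U(s'-t)\chi_tU(t-s)$ has the kernel
\[K_{s'-s}(x'-x)\,(U(\tau)\chi_t)(x_*),\qquad\tau=\frac{(t-s)(s'-t)}{s'-s}\le t,\quad x_*=\frac{(s'-t)x+(t-s)x'}{s'-s}.\]
Let $x\in\mathrm{supp}f(s)$ and $x'\in\mathrm{supp}f(s')$. By concavity of $s^{9/10}$ we have $|x_*|\le\frac12t^{9/10}$, so $\chi_t(x_*)=0$. Therefore
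\[|(U(\tau)\chi_t)(x_*)|\lesssim\tau\|\widehat{\Delta\chi_t}\|_1\lesssim t^{-4/5}.\]
It follows that
\[|\la\chi_tr_2(t),e(t)\ra|\lesssim t^{-4/5}\int_0^t\int_t^\infty(s'-s)^{-3/2}ds'ds\lesssim t^{-3/10}.\]
To justify this, first restrict $s'$ to a bounded interval and truncate $f$ to be bounded, then pass to the limit using \eqref{str} and weak convergence.

On the other hand $\la U(t)h,e(t)\ra\to0$ by weak convergence. Also $\|(1-\chi_t)U(t)h\|_2\to0$, by the dispersive estimate and density. Subtracting, $\la\chi_te,e\ra\to0$.
\end{proof}

Let $\mathbf 1_t$ be the indicator function of $|x|>\frac12t^{9/10}$. Constants may now depend on $M$. Since $r$ is bounded in $H^1$, summing over unit balls gives, for large $t$,
\[\|\mathbf 1_t\N(r)\|_{6/5}\lesssim\sup_{|y|\ge t^{9/10}/4}\|r\|_{L^q(B(y,1))}.\]
Here we used $\|\N(r)\|_{L^{q'}(B)}\lesssim\|r\|_{L^q(B)}^3$ and $\sum_B\|r\|_{L^q(B)}^2\lesssim\|r\|_{H^1}^2$. For $t\in[t_1,2t_1]$ apply Lemma \ref{lem:rot} with $\ell=t_1^{9/10}/(4M)$. The right side is $\lesssim\|r_{\rm s}\|_6+m+n_\ell$, and
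\[\int_{t_1}^{2t_1}n_\ell^2\,dt\lesssim t_1\ell^{-8/7}\lesssim t_1^{-1/35}.\]
This is summable over dyadic $t_1$. Hence $\mathbf 1_t\N(r)\in L^2L^{6/5}$. By (H1), $\mathbf 1_tVr\in L^1L^2$.

So all source terms in \eqref{r} lie in $\mathbf S'(0,\infty)$, except $f=-\im(1-\mathbf 1_t)(Vr+\N(r))$. Thus $r=r_1+r_2$, where $U(-t)r_1(t)$ converges in $L^2$ and $r_2$ is as in Lemma \ref{lem:dd}. Let $h_+$ be the weak limit of $U(-t)r(t)$. Lemma \ref{lem:dd} gives \eqref{trapped}. The bounds on $h_+$ and $u_{\rm tr}$ follow from \eqref{mass} and Lemma \ref{lem:grad}. Theorem \ref{thm1} is proved.\qed

\subsection{Potentials with at most one eigenvalue}

By \eqref{zeta} and \eqref{rhoS}, $\|\zeta'\|_{L^1}\lesssim\E$. This gives the convergence of $\zeta\exp(\im\int E_\zeta)$. By \eqref{rho} and \eqref{rhoS}, $\rho$ solves the free equation with a source of norm $\lesssim\E$ in $\mathbf S'$.

Let $D=\partial_{x_a}-\frac\im2(v_1^0)_a$ and $\varrho=D\rho$. Then $\|\varrho(0)\|_2\lesssim M_1\epsilon$. By gauge invariance $D\N(u)=\N'(u)Du$. Apply $D$ to
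\begin{multline*}
\rho_t=-\im H\rho-\im\Big[\N(u)-\sum_j\N(\Phi_j)-\N(\Psi)\Big]-\im V\sum_j\Phi_j\\
+\sum_jT_j(\mathcal R_j-\T_j\Xi_j')-D_\zeta\Psi\,\zeta' .
\end{multline*}
We claim that the result is, on every bounded time interval,
\begin{equation}\label{Drho}
\varrho_t=-\im H\varrho+\sum_jT_j\mathcal V_jT_j^{-1}\varrho+\mathcal F,\qquad\|\mathcal F\|_{\mathbf S'}\lesssim M_1\E+o(1)\|\varrho\|_{\mathbf S}.
\end{equation}
Indeed, $\N'(u)-\sum_j\N'(T_j\phi_{\omega_j^0})$ is the sum of a term of norm $o(1)$ in $L^\infty_tL^{3/2}$ and a term bounded by $C\iota(t)$. This accounts for $o(1)\|\varrho\|_{\mathbf S}$. The other nonlinear terms satisfy
\begin{align*}
|(\N'(u)-\N'(\Phi_j))D\Phi_j|&\lesssim\Big(|r|+|r|^{p-1}+\sum_{l\ne j}|\Phi_l|\Big)|D\Phi_j|,\\
|(\N'(u)-\N'(\Psi))D\Psi|&\lesssim\Big(|\rho|+|\rho|^{p-1}+\sum_l|\Phi_l|\Big)|D\Psi| .
\end{align*}
Applying $D$ to a profile $T_j\psi$, or to $\Psi$, costs a factor $M_1$. So these terms and all the remaining ones are $O(M_1(\sum_j\n_j+\|\rho\|_6))$ in $L^{6/5}$ plus $O(M_1(\iota+|\zeta'|))$ in $L^2$. This proves \eqref{Drho}.

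Integration by parts bounds $P_dT_j^{-1}\varrho$, and in case (b) the component of $\varrho$ along $\psi_0$, by $CM_1\min\{\|\rho\|_2,\|\rho\|_6\}$. Apply Lemma \ref{lem:one} to $T_j^{-1}\varrho$ with $F=0$. The contributions of $V\varrho$ and of the other ground states are controlled by \eqref{off}, and those of $\varrho(0)$ and $\mathcal F$ by \eqref{str}. We get
\[\|T_j^{-1}\varrho\|_{L^2X_-}\lesssim M_1\E+o(1)\|\varrho\|_{\mathbf S}.\]
The Strichartz estimates for $H$, applied to \eqref{Drho}, now give $\|\varrho\|_{\mathbf S}\lesssim M_1\E+o(1)\|\varrho\|_{\mathbf S}$. The left side is finite on bounded intervals, so $\|\varrho\|_{\mathbf S(0,\infty)}\lesssim M_1\E$.

Therefore $\varrho$ also solves the free equation with a source in $\mathbf S'(0,\infty)$. So $U(-t)\rho(t)$ converges in $H^1$ to some $h_+$, and \eqref{W1} follows by interpolation. With $A_j=\phi_j[\omega_j,z_j]-\phi_{\omega_j}$, this proves Theorem \ref{thm2}.\qed

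\end{document}
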